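\documentclass{article}

\title{Classification of irreducible unitary $p$-adic Banach representations in terms of supercuspidals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amsthm, amssymb}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{mythm}[mydef]{Theorem}
\newtheorem{mylem}[mydef]{Lemma}
\newtheorem{myprop}[mydef]{Proposition}
\newtheorem{Theorem}{Theorem}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ot}{\mathbin{\widehat{\otimes}}}

\begin{document}

\maketitle

\begin{abstract}
\noindent We classify the irreducible admissible unitary Banach space representations of a $p$-adic reductive group in terms of the supercuspidal representations of its Levi subgroups. We also determine exactly when a Banach principal series, unitary or not, is irreducible. This proves a sharp form of a conjecture of Schneider.
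\end{abstract}

\section{Introduction}

Fix a prime $p$ and finite extensions $F$ and $K$ of $\Qp$. The ring of integers of $K$ will be $R$, with uniformiser $\pi$ and residue field $k$. Let $G$ be the group of $F$-points of a connected reductive group. A good example to keep in mind is $GL_n(F)$, but we place no restriction on $G$ or on $p$.

Each compact open subgroup $H$ of $G$ has Iwasawa algebras
\[
RH=\varprojlim_{H'\unlhd_o H}R[H/H'],\qquad KH=K\otimes_R RH,\qquad kH=k\otimes_R RH .
\]

\begin{mydef}
A \emph{representation} of $G$ is a $K$-Banach space with a continuous linear action of $G$. It is \emph{admissible} if its dual is finitely generated over $KH$, and \emph{unitary} if its topology is given by a $G$-invariant norm. It is \emph{irreducible} if it has exactly two closed invariant subspaces.
\end{mydef}

Duality identifies the irreducible admissible representations of $H$ with the simple $KH$-modules \cite{ST}. The wish to classify these lies behind the study of the ideals of $KH$ by Ardakov and Wadsley \cite{AW} and by Mann \cite{Mann}. The main step in \cite{Mann} is to show that a module $KH\otimes_{K(H\cap P)}V_\lambda$, induced from a finite-dimensional module over a parabolic subgroup, embeds in an affinoid highest-weight module. Thus certain quotients of the induced module have to be ruled out, and this is done case by case in type D.

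Such modules are dual to parabolically induced representations, and their quotients are dual to closed subrepresentations. We will study these subrepresentations for all groups at once, and we allow the inducing representation to be infinite-dimensional. This gives access to two basic questions.

\bigskip

\noindent\emph{Question 1}: how are the irreducible admissible unitary representations of $G$ built from supercuspidal representations of Levi subgroups?

\bigskip

\noindent\emph{Question 2}: for which finite-dimensional $\sigma$ is the principal series $\Ind_P^G\sigma$ irreducible?

\bigskip

For smooth representations in characteristic $p$, Question 1 was answered by Barthel and Livn\'e for $GL_2$ \cite{BL}, by Herzig for $GL_n$ \cite{Her}, by Abe for split groups \cite{Abe}, and by Abe, Henniart, Herzig and Vign\'eras in general \cite{AHHV}. Deformations of such induced representations are studied in \cite{HSS}. Reduction modulo $\pi$ does not by itself answer Question 1, because the reduction of a supercuspidal representation may have infinite length and need not have any supercuspidal constituent.

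For Question 2, Schneider conjectured a sufficient condition when $G$ is split, semisimple and simply connected \cite[Conjecture 2.5]{Sch}. Some cases follow from the work of Orlik and Strauch \cite{OS}. The strongest results known to us are due to Abe and Herzig. They obtain the optimal criterion when $\sigma$ is finite-dimensional and unitary \cite{AH1}, and when $G=GL_n(F)$ with $n\leq 3$ \cite{AH2}. They also prove a variant of Schneider's conjecture for $GL_n(F)$, and for other split groups under stronger hypotheses \cite{AH1}.

We will answer both questions. The following definitions are modelled on \cite{AHHV}, and use the notation of \S\ref{notation}.

\begin{mydef}
An irreducible admissible unitary representation of $G$ is \emph{supercuspidal} if it is not a subquotient of $\Ind_P^G\sigma$ for any proper parabolic subgroup $P=MN$ and irreducible admissible unitary representation $\sigma$ of $M$.

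Let $P=MN$ be a standard parabolic subgroup and $\sigma$ a supercuspidal representation of $M$. Define a standard parabolic subgroup $P(\sigma)$ by
\[
\Delta_{P(\sigma)}=\Delta_P\cup\{\alpha\in\Delta\mid Z\cap G_\alpha\text{ acts trivially on }\sigma\}.
\]
Then $\sigma$ extends uniquely to a representation $e(\sigma)$ of $P(\sigma)$ that is trivial on $N$. For $P\subseteq Q\subseteq P(\sigma)$, put
\[
\St_Q^{P(\sigma)}=C(P(\sigma)/Q,K)\Big/\sum_{Q\subsetneq Q'\subseteq P(\sigma)}C(P(\sigma)/Q',K),
\]
\[
I(P,\sigma,Q)=\Ind_{P(\sigma)}^G\big(e(\sigma)\ot\St_Q^{P(\sigma)}\big).
\]
\end{mydef}

\begin{Theorem}\label{thm1}
\begin{enumerate}
\item[(i)] Each $I(P,\sigma,Q)$ is irreducible, admissible and unitary.
\item[(ii)] If $\sigma$ is supercuspidal, then $\Ind_P^G\sigma$ has finite length. Its composition factors are the $I(P,\sigma,Q)$ with $P\subseteq Q\subseteq P(\sigma)$, each occurring once.
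\item[(iii)] Every irreducible admissible unitary representation of $G$ is isomorphic to some $I(P,\sigma,Q)$, and it determines $P$, $Q$ and the isomorphism class of $\sigma$.
\end{enumerate}
\end{Theorem}

For example, let $\sigma$ be a supercuspidal representation of a block-diagonal Levi subgroup of $GL_n(F)$. Then $\Ind_P^G\sigma$ is irreducible unless there are two adjacent blocks of size one in which the matrices $\mathrm{diag}(t,t^{-1})$ all act trivially on $\sigma$. As in characteristic $p$, the theorem does not describe the supercuspidal representations themselves.

\begin{Theorem}\label{thm2}
Let $P=MN$ be a standard parabolic subgroup and $\sigma$ an irreducible finite-dimensional representation of $M$, not necessarily unitary.
\begin{enumerate}
\item[(i)] Every irreducible closed subrepresentation of $\Ind_P^G\sigma$ equals $\Ind_Q^G\tau$ for some $Q\supseteq P$ and some finite-dimensional subrepresentation $\tau$ of $\Ind_P^Q\sigma$.
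\item[(ii)] $\Ind_P^G\sigma$ is reducible if and only if, for some $\alpha\in\Delta\setminus\Delta_P$, the representation $\Ind_P^{P_\alpha}\sigma$ has a non-zero finite-dimensional subrepresentation. Here $\Delta_{P_\alpha}=\Delta_P\cup\{\alpha\}$.
\item[(iii)] Suppose $G$ is split, $K$ contains a normal closure of $F$, and $\chi$ is a continuous character of the maximal torus $Z$. Then $\Ind_B^G\chi$ is reducible if and only if there are a simple root $\alpha$ and integers $n_\kappa\geq0$ with
\[
\chi(\alpha^\vee(t))=\prod_{\kappa:F\to K}\kappa(t)^{-n_\kappa}\qquad\text{for all }t\in F^\times .
\]
\end{enumerate}
\end{Theorem}

Schneider's conjecture predicts irreducibility when a $\rho$-shifted form of the last condition fails for every \emph{positive} root. (When $F\neq\Qp$ one has to allow all embeddings $\kappa$, as in \cite{AH1}.) Part (iii) proves this, and shows that only the simple roots matter.

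Both theorems rest on a statement about supports. Let $V$ be a non-zero closed subrepresentation of $\Ind_P^G\sigma$, and consider the following condition on a compact subset $Y$ of $G/P$.

\bigskip

\noindent\textbf{Condition (A)}: every neighbourhood of $Y$ contains the support of a non-zero element of $V$.

\bigskip

\noindent We call $Y$ \emph{minimal} if it satisfies Condition (A) and no proper compact subset does.

\begin{mythm}\label{supportthm}
Let $\sigma$ be any admissible representation of $M$, and $V$ a non-zero closed subrepresentation of $\Ind_P^G\sigma$. Then there is a standard parabolic subgroup $Q$ such that $QP/P$ is minimal. If $\sigma$ is finite-dimensional, we can take $Q\supseteq P$.
\end{mythm}

\subsection{Main approach}

Suppose $Y$ is minimal. An element of $V$ supported near $Y$ is then determined by its restriction to a small ball around any point of $Y$. So the space of such elements embeds in the space of sections over each of these balls.

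We compare two embeddings of this kind by measuring how fast the powers of $u-1$ decay modulo $\pi$, for a group element $u$ close to $1$. If $u$ acts trivially on the fibre at one point of $Y$, the decay is very fast. If $u$ moves another point of $Y$ off $Y$, it is slow. Hence $Y$ is infinitesimally stable under the unipotent radicals attached to all its points, and this forces $Y$ to come from a parabolic subgroup $Q$.

When $Q\supseteq P$, it follows that $V$ contains a representation induced from $Q$. For other $Q$, and unitary $\sigma$, we use the functions supported near $Y$ to construct a non-zero ordinary part of $\sigma$. Supercuspidality then restricts $Q$.

The use of $p$-power iterates of group elements to constrain modules over Iwasawa algebras goes back to \cite{AWZ} and \cite{Ard}. Searching for functions of small support is also the strategy of \cite{AH1}, where they are found by means of locally analytic and smooth representations. We do not use either theory in characteristic zero, nor do we use Serre weights.

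\subsection{Notation}\label{notation}

By restriction of scalars we regard $G$ as the group of $\Qp$-points of a reductive group $\mathbf G$ over $\Qp$. Algebraic groups and varieties are written in bold, and Lie algebras in Gothic letters. Put $d=\dim\mathfrak g$.

Fix a maximal split torus with centraliser $Z$, and a minimal parabolic subgroup $B\supseteq Z$. Let $\Delta$ be the set of simple relative roots.

\begin{itemize}
\item $G_\alpha$ is the subgroup generated by the root subgroups for $\pm\alpha$.
\item A parabolic subgroup $P$ is \emph{standard} if it contains $B$. We then write $P=MN$ with $Z\subseteq M$, and $\Delta_P$ for the simple roots of $M$. The unipotent radical opposite to $N$ is $\bar N$.
\item $X=G/P$ has base point $x_0$. For $x=gx_0$ we put $P_x=gPg^{-1}$ and $N_x=gNg^{-1}$.
\end{itemize}

\section{Background}

\subsection{Preliminaries about Iwasawa algebras}\label{prelim}

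The ring $KH$ is noetherian, and duality is an anti-equivalence from admissible representations of $H$ to finitely generated $KH$-modules \cite[Theorem 3.5]{ST}. This has the following consequences for admissible representations.

\begin{itemize}
\item Closed subrepresentations and quotients are admissible, and continuous equivariant maps have closed image. So an injective such map is a homeomorphism onto its image, and a finite sum of closed subrepresentations is closed.
\item Descending chains of closed subrepresentations stabilise. In particular, a non-zero admissible representation of $G$ has an irreducible closed subrepresentation.
\item If $V^0$ is an $H$-stable unit ball of $V$, then the $k$-linear dual $(V^0/\pi V^0)^\vee$ is a finitely generated $kH$-module.
\end{itemize}

Given a lattice $\mathfrak g_0\subseteq\mathfrak g$, put $H_a=\exp(p^a\mathfrak g_0)$. For large $a$ this is a uniform group, and $H_{a+m}$ is its subgroup of $p^m$-th powers. If $a$ is large compared with $s$, then $\exp$ induces a group isomorphism $p^a\mathfrak g_0/p^{a+s}\mathfrak g_0\to H_a/H_{a+s}$.

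Let $J$ be the maximal ideal of $kH_a$. Then $\gr_J kH_a$ is a polynomial ring on the symbols of the elements $\exp(p^ay_i)-1$, where $y_1,\dots,y_d$ is a basis of $\mathfrak g_0$ \cite[Chapter 7]{DDMS}. Consequently the Artin--Rees lemma holds for $J$. Moreover $h-1\in J^{p^m}$ for $h\in H_{a+m}$, and $J^{dp^m}$ maps to zero in $k[H_a/H_{a+m}]$.

\subsection{Induced representations}

Let $\sigma$ be an admissible representation of $M$, inflated to $P$. Put
\[
\Pi=\Ind_P^G\sigma=\{f:G\to\sigma\text{ continuous}\mid f(gb)=b^{-1}f(g)\text{ for }g\in G,\ b\in P\},
\]
with $G$ acting by left translation. This is admissible, and induction is exact and transitive.

Choose a compact open subgroup $G_0$ with $G=G_0P$, and a $(G_0\cap P)$-invariant norm on $\sigma$. Put $|f|(gx_0)=\|f(g)\|$ for $g\in G_0$, and $\|f\|=\sup_X|f|$. When $\sigma$ is unitary we use an $M$-invariant norm, so that $|gf|(gx)=|f|(x)$ for all $g\in G$.

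Supports are regarded as subsets of $X$. For a compact open set $D\subseteq X$, let $\Pi(D)$ be the space of elements supported in $D$. It is an admissible representation of $H_a$ for large $a$, and multiplication by the characteristic function of $D$ is an $H_a$-equivariant \emph{restriction} map $\Pi\to\Pi(D)$. For a subspace $V$ we put $V(D)=V\cap\Pi(D)$.

\begin{mylem}\label{inducedlem}
Let $Q\supseteq P$. A closed subrepresentation $V$ of $\Pi$ that is stable under multiplication by $C(G/Q,K)$ equals $\Ind_Q^G\tau$ for a closed subrepresentation $\tau$ of $\Ind_P^Q\sigma$.
\end{mylem}

\begin{proof}
Let $\tau$ be the closure of $\{f|_Q\mid f\in V\}$. Since $V$ is $G$-stable, it lies in $\Ind_Q^G\tau$. For the same reason, any $f\in\Ind_Q^G\tau$ can be approximated by an element of $V$ over a neighbourhood of any point of $G/Q$. These approximations can be patched using a finite partition of $G/Q$ into open sets.
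\end{proof}

\subsection{Ordinary parts}\label{ordsec}

Let $Q$ be a standard parabolic subgroup with Levi subgroup $L$, and let $U$ be the opposite unipotent radical. Fix a compact open subgroup $U_0\subseteq U$, and put $L^+=\{t\in L\mid tU_0t^{-1}\subseteq U_0\}$. Choose $z\in L^+$, central in $L$, with $\bigcap_m z^mU_0z^{-m}=1$. Then $L$ is generated as a monoid by $L^+$ and $z^{-1}$.

If $V$ is an admissible unitary representation of $G$, then $L^+$ acts on $V^{U_0}$ by the Hecke operators
\[
h_t(f)=\sum_{n\in U_0/tU_0t^{-1}}ntf .
\]
We use the following results of Emerton (\cite[\S 3 and Theorem 4.4.6]{Em1}, \cite[\S 3]{Em2}).

\begin{itemize}
\item The operators $h_z^{m!}$ converge pointwise to an idempotent $\varepsilon$. The action of $L^+$ on $\Ord_QV:=\varepsilon V^{U_0}$ extends to an admissible unitary representation of $L$.
\item $\Hom_G(\Ind_Q^G\tau,V)\cong\Hom_L(\tau,\Ord_QV)$ for every admissible unitary $\tau$.
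\end{itemize}

\noindent Emerton indexes this functor by the opposite of $Q$. If $V$ is supercuspidal and $Q\neq G$, then $\Ord_QV=0$, as we see by taking $\tau$ to be an irreducible subrepresentation of $\Ord_QV$.

\subsection{Generalised Steinberg representations}\label{stsec}

In this subsection $\sigma$ is supercuspidal. The existence and uniqueness of $e(\sigma)$ is \cite[II.7]{AHHV}, whose proof is group-theoretic and applies to $\sigma^0/\pi^n\sigma^0$ for every $n$. It also shows that $e(\sigma)$ is admissible and unitary.

\begin{mylem}\label{orthlem}
No $G_\beta$ with $\beta\in\Delta_P$ acts trivially on $\sigma$. The sets $\Delta_P$ and $\Delta_{P(\sigma)}\setminus\Delta_P$ are orthogonal.
\end{mylem}

\begin{proof}
Suppose $G_\beta$ acts trivially, and let $M'N'$ be the parabolic subgroup of $M$ with simple roots $\Delta_P\setminus\{\beta\}$. The normal subgroup of $M$ generated by $G_\beta$ contains all root subgroups in the connected component of $\beta$. So it contains $N'$, and together with $M'$ it generates $M$. Therefore $\sigma|_{M'}$ is irreducible and admissible, and $\sigma$ embeds in $\Ind_{M'N'}^M(\sigma|_{M'})$. This contradicts supercuspidality.

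If $\alpha\in\Delta_{P(\sigma)}\setminus\Delta_P$, then the kernel of $e(\sigma)$ is a normal subgroup of $P(\sigma)$ containing $G_\alpha$. It therefore contains $G_\beta$ for every $\beta\in\Delta_P$ adjacent to $\alpha$, so there is no such $\beta$.
\end{proof}

Let $G'$ be the subgroup generated by the $G_\alpha$ with $\alpha\in\Delta_{P(\sigma)}\setminus\Delta_P$. It acts trivially on $e(\sigma)$. For a ring $\Lambda$, define $\St_Q(\Lambda)$ in the same way as $\St_Q^{P(\sigma)}$, using locally constant $\Lambda$-valued functions. We need three facts from \cite{GK} and \cite{Ly}; see also \cite[II.8]{AHHV} and \cite[\S 3]{AHV}.

\begin{enumerate}
\item[(S1)] The groups $\St_Q(\mathbb Z)$ are free, and $C^\infty(P(\sigma)/P,\mathbb Z)$ has a filtration by subrepresentations whose factors are the $\St_Q(\mathbb Z)$ for $P\subseteq Q\subseteq P(\sigma)$, each occurring once.
\item[(S2)] $\St_Q(k)$ is an absolutely irreducible representation of $G'$.
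\item[(S3)] The compactly supported locally constant functions on the open $B$-orbit in $P(\sigma)/Q$ inject into $\St_Q(\mathbb Z)$.
\end{enumerate}

\noindent In particular, the $\pi$-adic completion of $\St_Q(R)$ is a unit ball of $\St_Q^{P(\sigma)}$.

\begin{mylem}\label{tensorlem}
The representation $e(\sigma)\ot\St_Q^{P(\sigma)}$ is irreducible. If $g\in Z$ acts trivially on it, then $g$ acts trivially on $\sigma$.
\end{mylem}

\begin{proof}
Write $S=\St_Q^{P(\sigma)}$, with unit ball $S^0$. Let $v_1,\dots,v_r\in S^0$ be linearly independent modulo $\pi$. By (S2) and the density theorem, $R[G']\cdot(v_1,\dots,v_r)$ surjects onto $(S^0/\pi S^0)^r$, hence onto $(S^0/\pi^nS^0)^r$ for every $n$. So every operator $\theta$ on $S$ of norm at most $1$ is a pointwise limit of a net in $R[G']$. It follows that $1\otimes\theta$ preserves each closed subrepresentation $W$ of $e(\sigma)\ot S$. Taking $\theta$ of rank one, we get $W=\sigma'\ot S$ for a closed subspace $\sigma'$. This subspace is $M$-stable, so it is $0$ or $\sigma$.

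If $g$ acts trivially on the tensor product, it acts on $S$ by a scalar $c$ and on $\sigma$ by $c^{-1}$. But $g$ permutes the characteristic functions of the compact open subsets of the open $B$-orbit, so $c=1$ by (S3).
\end{proof}

\begin{myprop}\label{ordprop}
Let $P'=M'N'$ be a standard parabolic subgroup. If $Q\not\subseteq P'$, then $\Ord_{P'}I(P,\sigma,Q)=0$. If $Q\subseteq P'$, then $\Ord_{P'}I(P,\sigma,Q)$ is the representation $I(P\cap M',\sigma,Q\cap M')$ of $M'$.
\end{myprop}

\begin{proof}
We quote two formulas of Abe, Henniart and Vign\'eras \cite[\S\S 5--6]{AHV}. They hold naturally in $\rho$, for admissible smooth representations over $R/\pi^n$. First, for a standard parabolic subgroup $P_1=M_1N_1$,
\[
\Ord_{P'}\Ind_{P_1}^G\rho\cong\Ind_{P_1\cap M'}^{M'}\Ord_{P'\cap M_1}\rho .
\]
Second, suppose that $\Delta_P$ is orthogonal to $\Delta\setminus\Delta_P$, and that a representation $\rho$ of $M$ extends to $G$ trivially on $N$. Then $\Ord_{P'}(e(\rho)\otimes\St_Q^G)$ is $e(\Ord_{P'\cap M}\rho)\otimes\St_{Q\cap M'}^{M'}$ if $\Delta_Q\subseteq\Delta_P\cup\Delta_{P'}$, and is zero otherwise.

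Apply the first formula with $P_1=P(\sigma)$, and the second in $M_1$ to $\rho_n=\sigma^0/\pi^n\sigma^0$. If $P\subseteq P'$, then $\Ord_{P'\cap M}\rho_n=\rho_n$, and the result follows on passing to the limit. Otherwise, the artinian objects $\Ord_{P'\cap M}\rho_n$ have zero inverse limit, since $\sigma$ is supercuspidal. So they form a pro-zero system, and $\Ord_{P'}I(P,\sigma,Q)=0$.
\end{proof}

\section{Proving Theorems \ref{thm1} and \ref{thm2}}

\subsection{Outline}

Until \S\ref{mainproofs}, $\sigma$ is an arbitrary admissible representation of $M$, and $V$ is a non-zero closed subrepresentation of $\Pi=\Ind_P^G\sigma$. The set $X$ satisfies Condition (A), and the empty set does not.

\begin{mylem}\label{minlem}
Every compact set satisfying Condition (A) contains a minimal set. If $Y$ is minimal and $D$ is a compact open set meeting $Y$, then for all large $a$ the restriction map $V(H_aY)\to\Pi(D)$ is a closed embedding.
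\end{mylem}

\begin{proof}
An open set containing the intersection of a chain of compact sets contains a member of the chain. So the first statement follows from Zorn's lemma.

The set $Y\setminus D$ does not satisfy Condition (A). For large $a$, the set $H_aY\setminus D=H_a(Y\setminus D)$ therefore contains the support of no non-zero element of $V$. So restriction is injective, and it is a map between admissible representations of $H_a$.
\end{proof}

The proof is now organised as follows.

\begin{itemize}
\item In \S\ref{growthsec} we attach a growth rate to an admissible representation and a group element, and estimate it in two ways.
\item In \S\ref{minsec} we compare these estimates by means of Lemma \ref{minlem}, and deduce Theorem \ref{supportthm}.
\item In \S\ref{contractsec} we treat the case $Q\supseteq P$, which is all that Theorem \ref{thm2} requires.
\item In \S\ref{unitarysec} we treat arbitrary $Q$ when $\sigma$ is unitary.
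\end{itemize}

\subsection{Growth rates}\label{growthsec}

Fix a lattice $\mathfrak g_0$, and let $H=H_a$ and $J$ be as in \S\ref{prelim}. We put $J^j=kH$ for $j\leq0$.

\begin{mydef}
Let $\cM$ be a finitely generated $kH$-module and $u\in H$. Define $\gamma(\cM,u)\in[0,\infty]$ to be the supremum of the $r\geq0$ for which there is an integer $c$ with
\[
(u-1)^iJ^j\cM\subseteq J^{j+\lfloor ri\rfloor-c}\cM\qquad\text{for all }i,j\geq0 .
\]
For an admissible representation $W$ of $H$, put $\gamma(W,u)=\gamma((W^0/\pi W^0)^\vee,u)$, where $W^0$ is an $H$-stable unit ball.
\end{mydef}

\begin{mylem}\label{serrelem}
If $\cM'$ is a submodule of $\cM$, then $\gamma(\cM,u)$ is the minimum of $\gamma(\cM',u)$ and $\gamma(\cM/\cM',u)$. Consequently $\gamma(W,u)$ does not depend on $W^0$, and $\gamma(W,u)\geq\gamma(W',u)$ whenever $W$ embeds in an admissible representation $W'$.
\end{mylem}

\begin{proof}
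Clearly $\gamma(\cM/\cM',u)\geq\gamma(\cM,u)$, and $\gamma(\cM',u)\geq\gamma(\cM,u)$ by the Artin--Rees lemma. Conversely, let $r>0$ be smaller than both. Put $\cM'_j=\cM'\cap J^j\cM$. By the Artin--Rees lemma we can choose $i\geq1$ and an integer $\delta\geq ri$ such that $\theta=(u-1)^i$ satisfies
\[
\theta\cM'_j\subseteq\cM'_{j+\delta},\qquad\theta J^j\cM\subseteq J^{j+\delta}\cM+\cM'_j
\]
for all $j$. By induction, $\theta^lJ^j\cM\subseteq J^{j+l\delta}\cM+\cM'_{j+(l-1)\delta}$ for $l\geq1$. Hence $\gamma(\cM,u)\geq r$.

Any two unit balls are commensurable, so the reduction of each has a finite filtration by subquotients of the reduction of the other. This proves independence. If $W\subseteq W'$, we may take $W^0=W\cap W'^0$, and then the reduction of $W$ embeds in that of $W'$.
\end{proof}

For $x\in X$, put $\mathfrak k_x=\mathfrak p_x$ if $\sigma$ is finite-dimensional, and $\mathfrak k_x=\mathfrak n_x$ otherwise.

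\begin{mylem}\label{fastlem}
Let $x\in X$, $y\in\mathfrak k_x\cap\mathfrak g_0$ and $s\geq1$. Then $x$ has a compact open neighbourhood $D$ such that $\gamma(\Pi(D),\exp(p^ay))\geq p^s$ for all large $a$.
\end{mylem}

\begin{proof}
Let $G_1$ be a compact open subgroup that preserves $\mathfrak g_0$ and acts trivially on $\mathfrak g_0/p^s\mathfrak g_0$, and put $D=G_1x$. Write $u=\exp(p^ay)$, and let $\cM$ be the dual of the reduction of $\Pi(D)$.

Consider the functionals $\ell:f\mapsto\ell_0(f(g))$, where $g\in G_0$, $gx_0\in D$ and $\ell_0\in(\sigma^0/\pi\sigma^0)^\vee$. They separate points, and submodules of $\cM$ are closed, so they generate $\cM$.

Fix such an $\ell$, and write $gx_0=g_1x$ with $g_1\in G_1$. The element $u'=\exp(p^a\Ad(g_1)y)$ of $H$ fixes $\ell$. Indeed, $g^{-1}u'g$ lies in $N$ if $\sigma$ is infinite-dimensional. If $\sigma$ is finite-dimensional, it lies in $P$, and acts trivially on $\sigma^0/\pi\sigma^0$ once $a$ is large, uniformly in $g$. Since $u\in H_{a+s}u'$, we obtain $(u-1)\ell\in J^{p^s}\ell$.

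For large $a$ the group $H/H_{a+s+1}$ is abelian, so $ub-bu\in J^{p^{s+1}}$ for all $b\in kH$. By the Leibniz rule, $ub-bu\in J^{j+p^s}$ for $b\in J^j$. Therefore $(u-1)J^j\ell\subseteq J^{j+p^s}\ell$ for all $j\geq 0$, and the lemma follows.
\end{proof}

For $y\in\mathfrak g$ and a locally analytic function $\phi$ on an open subset of $X$, write $(y\phi)(x)$ for the derivative of $\phi(\exp(ty)x)$ at $t=0$.

\begin{mylem}\label{slowlem}
Let $Y\subseteq X$ be compact, $x\in Y$ and $y\in\mathfrak g_0$. Suppose $\phi$ is analytic near $x$, vanishes on $Y$ near $x$, and has $(y\phi)(x)\neq0$. Then there are a compact open neighbourhood $D$ of $x$ and a constant $C$ with the following property for all large $a$.

If $W\subseteq\Pi(D)$ is closed and $H_a$-stable, and $W(H_{a+m}Y)\neq0$ for every $m\geq0$, then $\gamma(W,\exp(p^ay))\leq C$.
\end{mylem}

\begin{proof}
Choose $D$ so small that $\phi$ vanishes on $Y\cap D$ and $|y\phi|$ has a constant value $C_2>0$ on $D$. There is a constant $C_1$ such that, for all $x'\in D$, all large $b$, all $h\in H_b$ and all small $t$,
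\[
|\phi(hx')-\phi(x')|\leq C_1p^{-b},\qquad|\phi(\exp(ty)x')-\phi(x')|=C_2|t| .
\]
Fix an integer $c\geq0$ with $C_2p^c\geq C_1$. Let $a$ be large, and put $u=\exp(p^ay)$.

Let $m>c$. Reduce $W$ using the unit ball induced from $\Pi(D)$. The image of $W(H_{a+m}Y)$ in this reduction is a non-zero smooth representation of the pro-$p$ group $H_{a+m}$. So it contains a non-zero fixed vector $f$.

The support of $f$ lies in $H_{a+m}(Y\cap D)$, where $|\phi|\leq C_1p^{-a-m}$. For $0<i<p^{m-c}$, on the support of $u^if$ we have
\[
|\phi|=C_2|p^ai|>C_1p^{-a-m}.
\]
It follows that any $p^{m-c}$ consecutive translates of $f$ under $u$ have disjoint supports. Hence $(u^{-1}-1)^{p^{m-c}-1}f\neq0$.

Let $\cM$ be the dual of the reduction of $W$. Since $f$ is fixed by $H_{a+m}$, it annihilates $J^{dp^m}\cM$. Therefore $(u-1)^{p^{m-c}-1}\cM\not\subseteq J^{dp^m}\cM$. Letting $m\to\infty$ gives $\gamma(W,u)\leq dp^c$, and this bound does not depend on $a$ or $W$.
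\end{proof}

\subsection{Minimal sets}\label{minsec}

By a \emph{closed orbit} we mean a closed orbit in $\mathbf X=\mathbf G/\mathbf P$ of a parabolic subgroup $\mathbf Q$ defined over $\Qp$. Each $\mathbf Q$ has exactly one, because a Borel subgroup has exactly one fixed point. If $Q$ is standard, the rational points of its closed orbit form the set $QP/P$.

\begin{myprop}\label{orbitprop}
Let $Y$ be a minimal set. Then its Zariski closure $\mathbf Y$ is a closed orbit. If $\sigma$ is finite-dimensional, then $\mathbf Y$ is stable under $\mathbf P_x$ for every $x\in Y$.
\end{myprop}

\noindent The analytic part of the proof is the following lemma.

\begin{mylem}\label{tangentlem}
The Lie algebra of the stabiliser of $\mathbf Y$ contains $\mathfrak k_{x'}$ for every $x'\in Y$.
\end{mylem}

\begin{proof}
Let $y\in\mathfrak k_{x'}\cap\mathfrak g_0$. As we are in characteristic zero, it suffices to show that $y$ preserves the ideal sheaf of $\mathbf Y$. Suppose it does not. Then there are $x\in Y$ and a regular function $\phi$ near $x$ that vanishes on $Y$ and has $(y\phi)(x)\neq0$.

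Take $D$ and $C$ from Lemma \ref{slowlem}. Choose $s$ with $p^s>C$, and then a neighbourhood $D'$ of $x'$ as in Lemma \ref{fastlem}. Let $a$ be large, and put $u=\exp(p^ay)$. By Lemma \ref{minlem}, $V(H_aY)$ embeds in both $\Pi(D)$ and $\Pi(D')$.

By Condition (A), its image in $\Pi(D)$ satisfies the hypothesis of Lemma \ref{slowlem}. Using Lemma \ref{serrelem}, we obtain
\[
C\geq\gamma(V(H_aY),u)\geq\gamma(\Pi(D'),u)\geq p^s,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{orbitprop}]
Let $\mathbf S$ be the identity component of the stabiliser of $\mathbf Y$. By Lemma \ref{tangentlem} it contains $\mathbf N_x$ for all $x\in Y$, and it contains $\mathbf P_x$ if $\sigma$ is finite-dimensional.

Let $\mathbf Q$ be minimal among the parabolic $\Qp$-subgroups containing $\mathbf S$, and let $\mathbf L$ be its quotient by its unipotent radical $\mathbf N_Q$. The image $\bar{\mathbf S}$ of $\mathbf S$ lies in no proper parabolic $\Qp$-subgroup of $\mathbf L$. By the theorem of Borel and Tits \cite{BT}, $\bar{\mathbf S}$ is reductive.

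We use the trace form of a faithful representation of a reductive group. It is non-degenerate on the Lie algebra of each reductive subgroup, and the orthogonal of a parabolic subalgebra is the Lie algebra of its unipotent radical.

For $x\in Y$ we have $\mathfrak n_x\subseteq\mathfrak q$, so $\mathfrak n_Q\subseteq\mathfrak p_x$. The group $(\mathbf P_x\cap\mathbf Q)\mathbf N_Q$ is always parabolic, so here $\mathbf P_x\cap\mathbf Q$ is parabolic. Thus $x$ lies in the closed orbit of $\mathbf Q$, and hence so does all of $\mathbf Y$.

Now fix $x\in Y$. Let $\bar{\mathfrak p}$ and $\bar{\mathfrak n}$ be the images of $\mathfrak p_x\cap\mathfrak q$ and $\mathfrak n_x$ in $\mathfrak l$. Then $\bar{\mathfrak p}$ is parabolic and $\bar{\mathfrak n}^\perp=\bar{\mathfrak p}$. Since $\bar{\mathfrak n}\subseteq\bar{\mathfrak s}$, we have $\bar{\mathfrak s}^\perp\subseteq\bar{\mathfrak p}$, and so
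\[
\mathfrak l=\bar{\mathfrak s}\oplus\bar{\mathfrak s}^\perp=\bar{\mathfrak s}+\bar{\mathfrak p}.
\]
Therefore $\mathbf Sx$ is open in the irreducible variety $\mathbf Qx$. As $\mathbf Sx\subseteq\mathbf Y\subseteq\mathbf Qx$, we conclude that $\mathbf Y=\mathbf Qx$.
\end{proof}

So far we have only used that $V$ is stable under an open subgroup. We now use the whole of $G$. Fix a cocharacter $\lambda$ of the maximal split torus that pairs to zero with the roots of $M$, and positively with the roots of $\bar N$. Put $t_1=\lambda(p)$, so that conjugation by $t_1$ contracts $\bar N$.

\begin{proof}[Proof of Theorem \ref{supportthm}]
Among the closed orbits whose rational points satisfy Condition (A), choose one of least dimension. There is at least one, namely $\mathbf X$. Since $V$ is $G$-stable, we may assume that its set of rational points is $Y=QP/P=Lx_0$, where $Q$ is standard with Levi subgroup $L$.

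Suppose that a proper compact subset $Y'$ of $Y$ satisfies Condition (A). Translating by $L$, we may assume $x_0\notin Y'$. Let $O=(\bar N\cap L)x_0$ be the big cell of $Y$, and let $D$ be an open neighbourhood of $Y\setminus O$ in $X$. Then $Y\setminus D$ is a compact subset of $O$, so $t_1^m(Y\setminus D)$ misses $Y'$ for large $m$. In other words $t_1^{-m}Y'\subseteq D$. Hence $D$ contains the support of a non-zero element of $V$.

Thus $Y\setminus O$ satisfies Condition (A), and it contains a minimal set. By Proposition \ref{orbitprop}, the Zariski closure of this minimal set is a closed orbit. It has smaller dimension than $Y$, which is a contradiction.

So $Y$ is minimal. Its stabiliser in $G$ contains $B$, so is a standard parabolic subgroup, and we may take this to be $Q$. If $\sigma$ is finite-dimensional, then $Q\supseteq P$ by Proposition \ref{orbitprop}.
\end{proof}

\subsection{Use of contracting elements}\label{contractsec}

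\textbf{For this subsection and the next, fix a minimal set $Y=QP/P$ as in Theorem \ref{supportthm}, where $Q$ is the stabiliser of $Y$.}

Let $L$ be the Levi subgroup of $Q$, let $W_L$ be its relative Weyl group, and let $U$ be the opposite unipotent radical. Put
\[
t_w=(w\lambda)(p)\quad(w\in W_L),\qquad z=\prod_{w\in W_L}t_w .
\]
The cocharacter $\sum_w w\lambda$ is $W_L$-invariant, so $z$ is central in $L$. It fixes $Y$ pointwise. The roots of $U$ are negative and are permuted by $W_L$, so each $w\lambda$ pairs non-negatively with all of them.

\begin{mylem}
Conjugation by $z$ contracts $U$.
\end{mylem}

\begin{proof}
We must show that the centraliser $\mathfrak u'$ of $z$ in $\mathfrak u$ is zero. Its roots pair to zero with $\lambda$, so $\mathfrak u'\subseteq\mathfrak m$. It is also $L$-stable, so $\mathfrak u'\subseteq\mathfrak p_x$ for every $x\in Y$. Hence $\exp\mathfrak u'$ fixes $Y$ pointwise, and lies in $Q\cap U=1$.
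\end{proof}

Take $\mathfrak g_0$ to be a sum of lattices in the weight spaces of the maximal split torus, and let $H=H_a$ for some large $a$. Then $H=U_0Q_0$, where $U_0=H\cap U$ and $Q_0=H\cap Q$. We have $t_wU_0t_w^{-1}\subseteq U_0$ and $z^{-1}Q_0z\subseteq Q_0$. The set $U_0Y=HY$ is a compact open neighbourhood of $Y$. If $t$ is a product of the elements $t_w$, put
\[
U_t=tU_0t^{-1},\qquad V_t=V(U_tY)=tV(U_0Y).
\]

\begin{mylem}\label{stablelem}
There is a non-zero closed $H$-stable subspace $W\subseteq V(U_0Y)$ such that, for every $m\geq0$,
\[
W=\sum_{n\in U_0/U_{z^m}}nz^mW .
\]
\end{mylem}

\begin{proof}
Put $W_m=\sum_{n\in U_0}nV_{z^m}$. This is a finite sum of closed subspaces stable under a common open subgroup, so it is closed. It is non-zero by Condition (A). It is $H$-stable, since $V_{z^m}$ is $Q_0$-stable. Finally, $W_{m+1}=\sum_{n\in U_0}nzW_m$ and $W_1\subseteq W_0$. So the $W_m$ form a descending chain, and we take $W$ to be its eventual value.
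\end{proof}

\begin{myprop}\label{containprop}
Suppose $Q\supseteq P$. Then $V$ contains $\Ind_Q^G\tau$ for a non-zero closed subrepresentation $\tau$ of $\Ind_P^Q\sigma$. If $\sigma$ is finite-dimensional, then so is $\tau$.
\end{myprop}

\begin{proof}
Here $U$ embeds in $G/Q$, and $Y$ is the fibre of $X\to G/Q$ over the base point. The summands $nz^mW$ of Lemma \ref{stablelem} are supported over the disjoint cosets $nU_{z^m}$. So $W$ is stable under multiplication by the characteristic functions of these cosets, hence by all of $C(G/Q,K)$. The closure of the span of $GW$ is then of the form $\Ind_Q^G\tau$, by Lemma \ref{inducedlem}.

We regard $\tau$ as a subrepresentation of $\Ind_{P\cap L}^L\sigma$. If $0\neq f\in\tau$ has support $Y'$, then $\Ind_Q^G\tau$ has an element with support $U_{z^m}Y'$ for every $m$. So $Y'$ satisfies Condition (A), and $Y'=Y$ by minimality. Thus restriction of $\tau$ to any non-empty compact open subset of $Y$ is an embedding.

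Now suppose $\sigma$ is finite-dimensional. The subalgebras $\mathfrak p_x\cap\mathfrak l$ for $x\in Y$ span an ideal of $\mathfrak l$ containing a parabolic subalgebra, so they span $\mathfrak l$. Choose a basis $y_1,\dots,y_r$ of $\mathfrak l$ from their union, and work with the lattice that it spans. Apply Lemmas \ref{fastlem} and \ref{serrelem} to the group $L$, with $s=1$. For large $a$ we get $\gamma(\tau,\exp(p^ay_i))\geq p>1$ for every $i$.

Let $\cM$ be the dual of the reduction of $\tau$. The inequality implies that the symbol of each $\exp(p^ay_i)-1$ acts nilpotently on $\gr_J\cM$. These symbols generate the graded ring, so $\cM$ is finite-dimensional. Hence so is $\tau$.
\end{proof}

\subsection{The unitary case}\label{unitarysec}

In this subsection $\sigma$ is unitary, and we no longer assume that $Q$ contains $P$. Our aim is the following result.

\begin{myprop}\label{unitaryprop}
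The representation $\Ord_{Q\cap M}\sigma$ of $L\cap M$ has a non-zero closed subrepresentation on which $Z\cap G_\alpha$ acts trivially for every $\alpha\in\Delta_Q\setminus\Delta_P$.
\end{myprop}

The set $UY$ is open in $X$. Since $UL\cap P=(U\cap M)(L\cap P)$, there is a continuous $L$-equivariant map $q:UY\to Y$ with $q(nx)=x$ for $n\in U$ and $x\in Y$. Its fibres are the $U$-orbits. Let $V_c$ be the space of elements of $V$ with compact support in $UY$. For $f\in V_c$ and $x\in Y$, put
\[
\|f\|_x=\sup_{Ux}|f| .
\]
The group $U$ preserves each of these seminorms.

\begin{mylem}\label{fibrelem}
There is a constant $C$ such that $\|f\|\leq C\|f\|_x$ for all $f\in V_c$ and $x\in Y$.
\end{mylem}

\begin{proof}
Let $O_0$ be a compact open neighbourhood of $x_0$ in the big cell of $Y$. Apply Lemma \ref{minlem} with $D=U_0O_0$. We obtain $C$ such that
\begin{equation}\label{tube}
\|f\|\leq C\sup_{q^{-1}(O_0)}|f|
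\end{equation}
for all $f\in V$ supported in a certain neighbourhood of $Y$. A power of $z$ moves the support of any element of $V_c$ into this neighbourhood. Since $z$ is an isometry and preserves $q^{-1}(O_0)$, inequality \eqref{tube} holds on all of $V_c$.

Applying it to $t_1^{-m}f$ gives $\|f\|\leq C\sup_{q^{-1}(t_1^mO_0)}|f|$. The sets $t_1^mO_0$ shrink to $x_0$, and $|f|$ is continuous with compact support. So $\|f\|\leq C\|f\|_{x_0}$. Translation by $L$ gives the result for every $x$.
\end{proof}

The translates of $U_{z^m}Y$ under $U_0$ may overlap. The next lemma shows that functions in $V$ supported on them nevertheless behave as if their supports were disjoint.

\begin{mylem}\label{indeplem}
There is a constant $C'$ with the following property. Let $m\geq0$, let $n_i$ be coset representatives for $U_0/U_{z^m}$, and let $f_i\in V_{z^m}$. Then
\[
\max_i\|f_i\|\leq C'\Big\|\sum_in_if_i\Big\| .
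\]
\end{mylem}

\begin{proof}
Let $t$ be a product of the elements $t_v$, and put $t'=t_w^mt$ for some $w\in W_L$. We first prove the inequality with the constant $C$, for representatives $n_i$ of $U_t/U_{t'}$ and $f_i\in V_{t'}$.

Put $x=wx_0$. The support of $n_if_i$ meets $Ux$ inside $n_iU_{t'}x$. The stabiliser of $x$ in $U$ is $w(U\cap M)w^{-1}$, which is centralised by $t_w$. So any element of $U_t$ that fixes $x$ lies in $t_w^mU_tt_w^{-m}=U_{t'}$. It follows that the sets $n_iU_{t'}x$ are pairwise disjoint. By Lemma \ref{fibrelem},
\[
\max_i\|f_i\|\leq C\max_i\|f_i\|_x=C\Big\|\sum_in_if_i\Big\|_x\leq C\Big\|\sum_in_if_i\Big\| .
\]
The sum $\sum_in_if_i$ lies in $V_t$, so this step can be repeated. Since $z^m=\prod_wt_w^m$, we can take $C'=C^{|W_L|}$.
\end{proof}

\begin{mylem}\label{invlem}
The space $E=V(U_0Y)^{U_0}$ is non-zero.
\end{mylem}

\begin{proof}
Let $W$ be as in Lemma \ref{stablelem}. By Lemma \ref{indeplem}, each sum in that lemma is direct. For a coset $\Gamma=nU_{z^m}$ in $U_0$, let $e_\Gamma$ be the projection of $W$ onto $nz^mW$. These projections have norm at most $C'$, they are additive under subdivision of cosets, and $ne_\Gamma n^{-1}=e_{n\Gamma}$ for $n\in U_0$.

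For $f\in W$ the map $n\mapsto nf$ is uniformly continuous on $U_0$. So the Riemann sums
\[
\sum_{\Gamma\in U_0/U_{z^m}}e_\Gamma(n_\Gamma f),\qquad n_\Gamma\in\Gamma,
\]
converge as $m\to\infty$ to an element $\Theta(f)\in W$ that does not depend on the choices. It is $U_0$-invariant. Moreover
\[
\|e_\Gamma f-e_\Gamma\Theta(n_\Gamma^{-1}f)\|\leq C'\sup_{n\in\Gamma}\|f-nn_\Gamma^{-1}f\|,
\]
and the right-hand side tends to zero uniformly in $\Gamma$ as $m\to\infty$. If $\Theta$ were zero, then $f=\sum_\Gamma e_\Gamma f$ would be zero for every $f\in W$. So $\Theta\neq0$, and its image lies in $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unitaryprop}]
The closed subspace $E\subseteq V^{U_0}$ is stable under the Hecke operators $h_t$ for $t\in L^+$, because $tU_0Y\subseteq U_0Y$. By Lemma \ref{indeplem}, $\|f\|\leq C'\|h_z^mf\|$ for all $f\in E$ and $m\geq0$. So the idempotent $\varepsilon$ of \S\ref{ordsec} is injective on $E$, and is therefore the identity there. Thus $E\subseteq\Ord_QV$. It is stable under $h_z^{-1}=\lim h_z^{m!-1}$, so it is a subrepresentation for $L$.

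Define $\ev:E\to\sigma$ by $\ev(f)=f(1)$. On the orbit $Ux_0$, the support of $f\in E$ lies in $U_0x_0$, and $f$ is $U_0$-invariant. So $\|f\|_{x_0}=\|f(1)\|$, and $\ev$ is a closed embedding by Lemma \ref{fibrelem}. Its image is fixed by $U_0\cap M$.

Let $t\in L^+\cap M$ and $n\in U_0$. The function $ntf$ is supported in $ntU_0t^{-1}Y$. This set contains $x_0$ only if the coset $ntU_0t^{-1}$ has a representative in $U_0\cap M$. Hence
\[
(h_tf)(1)=\sum_{n\in(U_0\cap M)/t(U_0\cap M)t^{-1}}nt\,f(1).
\]
So $\ev$ intertwines the Hecke operators for $G$ and for $M$. The element $z$ is central in $L\cap M$ and contracts $U\cap M$, and $L\cap M$ is generated by $L^+\cap M$ and $z^{-1}$. Therefore $\ev$ is an $(L\cap M)$-equivariant embedding of $E$ in $\Ord_{Q\cap M}\sigma$.

Finally, let $u\in N\cap L\cap H$. Then $u$ normalises $U_0$, and $(h_uf)(1)=f(u^{-1})=f(1)$. As $\ev$ is injective, $u$ acts trivially on $E$. The kernel of the action of $L$ on $E$ is a normal subgroup, so it contains all of $N\cap L$. It therefore contains $G_\alpha$ for each $\alpha\in\Delta_Q\setminus\Delta_P$. So $\ev(E)$ is the required subrepresentation.
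\end{proof}

\subsection{Proof of main theorems}\label{mainproofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) Write $P_1=P(\sigma)=M_1N_1$ and $\sigma_1=e(\sigma)\ot\St_Q^{P_1}$. We have
\[
\Ind_P^{P_1}\sigma\cong e(\sigma)\ot C(P_1/P,K).
\]
So $\sigma_1$ is a subquotient of $\Ind_P^{P_1}\sigma$, and is an admissible unitary representation of $M_1$. It is irreducible by Lemma \ref{tensorlem}.

Let $V$ be a non-zero closed subrepresentation of $I(P,\sigma,Q)=\Ind_{P_1}^G\sigma_1$. Let $Y=Q'P_1/P_1$ be a minimal set given by Theorem \ref{supportthm}, where $Q'$ is its stabiliser.

Suppose there is a root $\alpha\in\Delta_{Q'}\setminus\Delta_{P_1}$. By Proposition \ref{unitaryprop}, $\Ord_{Q'\cap M_1}\sigma_1$ has a non-zero closed subrepresentation on which $Z\cap G_\alpha$ acts trivially. Apply Proposition \ref{ordprop} in the group $M_1$. It shows that $Q\cap M_1\subseteq Q'\cap M_1$ and
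\[
\Ord_{Q'\cap M_1}\sigma_1\cong e(\sigma)\ot\St_{Q\cap M'}^{M'},
\]
where $M'$ is the Levi subgroup of $Q'\cap M_1$. By Lemma \ref{tensorlem} for $M'$, this representation is irreducible, and $Z\cap G_\alpha$ must act trivially on $\sigma$. Then $\alpha\in\Delta_{P(\sigma)}$, a contradiction.

So $Y$ is a point and $Q'=P_1$. By Proposition \ref{containprop}, $V$ contains $\Ind_{P_1}^G\tau$ for a non-zero closed subrepresentation $\tau$ of $\sigma_1$. Hence $V=I(P,\sigma,Q)$.

\medskip

(ii) By (S1), $\Ind_P^{P_1}\sigma$ has a filtration by closed subrepresentations with factors $e(\sigma)\ot\St_Q^{P_1}$, one for each $Q$. Inducing to $G$ and using (i) gives a composition series. Its factors are pairwise non-isomorphic by the uniqueness proved next.

\medskip

(iii) By Proposition \ref{ordprop}, $Q$ is the smallest standard parabolic subgroup $P'$ with $\Ord_{P'}I(P,\sigma,Q)\neq0$. Moreover $\Ord_QI(P,\sigma,Q)$ is the restriction of $e(\sigma)$ to the Levi subgroup of $Q$. By Lemma \ref{orthlem}, $\Delta_P$ is the set of $\beta\in\Delta_Q$ for which $G_\beta$ acts non-trivially on this representation. Restricting it to $M$ recovers $\sigma$. This proves uniqueness.

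For existence, let $V$ be irreducible, admissible and unitary. Choose a minimal standard parabolic subgroup $P=MN$ with the property that $V$ is a subquotient of $\Ind_P^G\sigma$ for some irreducible admissible unitary $\sigma$. By exactness and transitivity of induction, $\sigma$ is supercuspidal. By (ii) and the Jordan--H\"older theorem, $V$ is isomorphic to some $I(P,\sigma,Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Theorem \ref{supportthm} and Proposition \ref{containprop}, every non-zero closed subrepresentation $V$ contains $\Ind_Q^G\tau$ for some $Q\supseteq P$ and some non-zero finite-dimensional subrepresentation $\tau$ of $\Ind_P^Q\sigma$. This proves (i).

If $Q=P$, then $\tau=\sigma$ and $V=\Ind_P^G\sigma$. Otherwise choose $\alpha\in\Delta_Q\setminus\Delta_P$. Restricting the functions in $\tau$ to $P_\alpha$ gives a non-zero finite-dimensional subrepresentation of $\Ind_P^{P_\alpha}\sigma$. Conversely, any such subrepresentation is proper, and induces to a proper non-zero closed subrepresentation of $\Ind_P^G\sigma$. This proves (ii).

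For (iii), restrict $\Ind_B^{P_\alpha}\chi$ along the homomorphism $SL_2(F)\to P_\alpha$ attached to $\alpha$. The result is the principal series of $SL_2(F)$ for the character $\chi\circ\alpha^\vee$. The finite-dimensional continuous representations of $SL_2(F)$ are the direct sums of the representations $\bigotimes_\kappa\mathrm{Sym}^{n_\kappa}\circ\kappa$. By Frobenius reciprocity, this tensor product embeds in the principal series precisely when $\chi\circ\alpha^\vee$ is its lowest weight $t\mapsto\prod_\kappa\kappa(t)^{-n_\kappa}$. In that case its image is the unique non-zero finite-dimensional $SL_2(F)$-subrepresentation, so it is stable under $P_\alpha$. Now apply (ii).
\end{proof}

\end{document}
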